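\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Nm}{\mathrm N}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Symb}{\mathrm{Symb}}
\newcommand{\Tr}{\mathrm{Tr}}
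\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Non-vanishing of $p$-adic heights]{On the non-vanishing of $p$-adic heights in the anticyclotomic tower of an imaginary quadratic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of weight two without complex multiplication, $K$ an imaginary quadratic field satisfying the Heegner hypothesis, and $p$ an odd good ordinary prime unramified in $K$. We prove that the cyclotomic derivative of the two-variable $p$-adic $L$-function of $f$ over $K$ is a non-zero measure on the Galois group of the ring class tower of conductor $p^\infty$. This gives the non-degeneracy of the $p$-adic height pairing for almost all characters in at least one branch of the tower. For certain pairs $(K,p)$ we obtain every branch.
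\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Main conjectures over the $\Z_p^2$-extension of an imaginary quadratic field $K$, such as those of Rubin \cite{Ru} and Johnson-Leung and Kings \cite{JLK}, lead to formulas for special values by descent. Where the $p$-adic $L$-function vanishes, the descent involves a $p$-adic regulator, and one needs to know that this regulator is not zero.

The basic example is an ordinary elliptic curve over $\Q$, or a newform $f$ of weight two, which satisfies the Heegner hypothesis for $K$. Its two-variable $p$-adic $L$-function $\cL$ vanishes at every anticyclotomic character. By the $p$-adic Gross--Zagier formula (\cite{PR}, \cite{Ho}, \cite{Di}), the derivative $\cL'$ in the cyclotomic direction interpolates the $p$-adic heights of Heegner points. Schneider's conjecture \cite{Sc} predicts that $\cL'$ is non-zero on every branch, that is, on every connected component of the space of anticyclotomic characters.

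Our main theorem (see \ref{main}) says that $\cL'\neq0$ for every $f$ without complex multiplication, every $K$ satisfying the Heegner hypothesis, and every odd good ordinary prime $p$ unramified in $K$. More precisely, $\cL'$ is non-zero on some branch above each character of the genus subgroup.

As a consequence (see \ref{heights}), for almost all characters of finite order in such a branch the $p$-adic height pairing is non-degenerate, and the order of vanishing of the $p$-adic $L$-function equals the Mordell--Weil rank.

In general we cannot prescribe the branch. We obtain all branches, and with them the anticyclotomic $\Z_p$-extension itself, only for the pairs $(K,p)$ listed in \ref{allbranches}. Among them are $(\Q(i),5)$ and $(\Q(\sqrt{-3}),7)$.

The Heegner points in the tower are known to be generically non-torsion by Cornut \cite{Co} and Vatsal \cite{Va}. Their $\Lambda$-adic height was studied by Mazur and Rubin \cite{MR}, who conjectured that the $\Lambda$-adic regulator is a unit. That precise conjecture was later withdrawn, and in \cite{Ho} the non-vanishing of the regulator appears as a hypothesis. With complex multiplication there are non-vanishing theorems of Bertrand \cite{Be}, Rubin (appendix to \cite{AH}), Burungale \cite{Bu} and Burungale--Disegni \cite{BuD}. They depend on transcendence theory or on Katz's $p$-adic $L$-function. Without complex multiplication, the results we know start from one character at which the derivative is seen to be non-zero, for instance by a computation or, as in \cite{Di}, through an exceptional zero.

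Our proof does not use Heegner points. Following Haran \cite{Ha}, we construct $\cL$ from Bianchi modular symbols. We restrict these symbols to the modular curve, as is done for Asai $L$-functions by Ghate \cite{Gh} and Loeffler--Williams \cite{LW}. This gives an overconvergent modular symbol $\nu$ over $\Q$ such that the central derivatives attached to all $U_p^n\nu$ are integrals against $\cL'$. We then project $\nu$ to the eigenvalue $p$ of $U_p$, which belongs to an Eisenstein series of critical slope. The coefficient of this series is a multiple of an Asai $L$-value at the edge of the critical strip. Its own $p$-adic $L$-function has a simple zero, with derivative $L_p(1,\chi)^2$ for an auxiliary Dirichlet character $\chi$. Neither $L$-value vanishes.

The factorization of the $p$-adic $L$-function of a critical Eisenstein series is due to Bella\"iche and Dasgupta \cite{BD}, and Steele \cite{St} obtained it from the Shintani modular symbol, following ideas of Stevens. We need it for a nebentypus of large $p$-power conductor, because varying this nebentypus is how we exclude other forms with the same eigenvalue. We therefore include a direct version of the Shintani construction.

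Section 1 collects facts on modular symbols, and section 2 reviews the two-variable $p$-adic $L$-function. The results are stated in section 3. Section 4 treats the eigenvalue $p$, and section 5 the restriction to the modular curve. Section 6 combines the two.

\section{Preliminaries}

\subsection{General notations}

Throughout, $f=\sum a_nq^n\in S_2(\Gamma_0(N))$ is a newform without complex multiplication. The imaginary quadratic field $K$ has ring of integers $\cO$, discriminant $D$ and quadratic character $\epsilon_K$. We fix a prime $p$ and embeddings of $\bar\Q$ into $\C$ and $\C_p$, and we assume:
\begin{itemize}
\item every prime dividing $N$ splits in $K$;
\item $p\nmid 2ND$ and $a_p$ is a $p$-adic unit.
\end{itemize}
Let $\alpha$ be the unit root of $X^2-a_pX+p$. Put $\delta:=\sqrt D$, so that $\cO_p:=\cO\otimes\Z_p=\Z_p\oplus\Z_p\delta$. We write $\log$ for the $p$-adic logarithm with $\log p=0$. The coefficient field $E$ is a finite extension of $\Q_p$, enlarged when necessary.

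The letter $\chi$ always denotes a non-trivial character of $\Z_p^*$ of $p$-power order, and $p^j$ is its conductor. Thus $j\ge2$, $\chi$ is even, and $\chi^2$ also has conductor $p^j$. ``Almost all'' means all but finitely many. For an integer $m>1$ prime to $p$, any given number is the value $\chi(m)$ for only finitely many $\chi$.

\subsection{Overconvergent modular symbols}\label{oms}

We refer to \cite{PS} for the general theory. Let $\Sigma$ be the group of $\gamma=\mat abcd\in\GL_2(\Z_{(p)})$ with $p^j\mid c$ and $\det\gamma>0$. For $M$ prime to $p$ put $\Gamma_M:=\Gamma_0(Mp^j)\subset\Sigma$.

Let $\mathbf A$ be the Banach space of functions $\Z_p\to E$ which are given by a convergent power series on each disc $a+p^j\cO_{\C_p}$, $a\in\Z_p$. Let $\mathbf D$ be its dual. A \emph{symbol} is a function $\nu\{r,s\}$ of $r,s\in\mathbb P^1(\Q)$ with $\nu\{r,s\}+\nu\{s,t\}=\nu\{r,t\}$. The group $\Sigma$ acts on $\mathbf A$ and on $\mathbf D$-valued symbols by
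$$
(F|\gamma)(x):=\chi(d^2/\det\gamma)F(\gamma x),\qquad
(\nu|\gamma)\{r,s\}(F|\gamma):=\nu\{\gamma r,\gamma s\}(F).
$$
Scalar matrices act trivially. Let $\Symb(M)$ be the Banach space of $\Gamma_M$-invariant symbols. It carries the compact operator
$$
(U\nu)\{r,s\}(F):=\sum_{a=0}^{p-1}\nu\Big\{\frac{r-a}p,\frac{s-a}p\Big\}\big(F(a+px)\big).
$$
Let $S(M)$ be the generalized eigenspace of $U$ for the eigenvalue $p$, and $e$ the Riesz projector onto it. By \cite{Se1}, $S(M)$ is finite dimensional and $e\nu$ lies in the closed span of the $U^n\nu$, $n\ge0$. Since $U$ is invertible on $S(M)$, the formula for $U^n$ extends the values of its elements to all locally analytic functions on $\Z_p$.

The \emph{specialization} $\rho(\nu)\{r,s\}:=\nu\{r,s\}(1)$ is a classical modular symbol of weight two, level $Mp^j$ and nebentypus $\chi^2$.

For $m$ prime to $p$ put $V_m\nu:=\nu|\diag(m,1)$. For a prime $\ell\nmid Mp$ there are two traces from level $M\ell$ to level $M$,
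$$
t_1\nu:=\sum_{\gamma\in\Gamma_{M\ell}\backslash\Gamma_M}\nu|\gamma,\qquad
t_2\nu:=\sum_{\gamma\in(\Gamma_M\cap\Gamma^0(\ell))\backslash\Gamma_M}\nu|\diag(\ell^{-1},1)\gamma .
$$
On symbols of level $M$ one has
\begin{equation}\label{traces}
t_1=t_2V_\ell=\ell+1,\qquad t_2=t_1V_\ell=T_\ell,
\end{equation}
where $T_\ell$ is the Hecke operator. These operators commute with $U$ and $\rho$.

\begin{definition}
For $i=0,1$ let $F_i\in\mathbf A$ be $\chi(x)(\log x)^i$ on $\Z_p^*$ and $0$ on $p\Z_p$. Put
$$
\lambda_i(\nu):=\nu\{\infty,0\}(F_i),\qquad
\lambda(\nu):=\lambda_0(\nu)+\varepsilon\lambda_1(\nu)\in E[\varepsilon]/(\varepsilon^2).
$$
\end{definition}

From $(F_0+\varepsilon F_1)|\diag(m,1)=(1+\varepsilon\log m)(F_0+\varepsilon F_1)$ we get
\begin{equation}\label{lambdaV}
\lambda(V_m\nu)=(1-\varepsilon\log m)\lambda(\nu).
\end{equation}

\subsection{Boundary symbols}

A \emph{boundary symbol} of level $M$ is a classical symbol $\{r,s\}\mapsto H(s)-H(r)$, where $H(\gamma r)=\chi(d)^2H(r)$ for $\gamma\in\Gamma_M$. As $\chi^2\neq1$, the symbol determines $H$, and we identify the two. We write cusps in lowest terms as $m/n$. Let $\cB(M)$ be the space of those $H$ which are supported on the cusps with $p^j\mid n$. Classical symbols are defined over $\bar\Q$, and we use them with complex as well as $p$-adic coefficients.

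For $t\mid M$ and a Dirichlet character $\omega$ modulo $(t,M/t)$ define
$$
H_{t,\omega}(m/n):=\begin{cases}\chi(m)^{-2}\,\omega(mn/t)&\text{if $p^j\mid n$ and $(n,M)=t$,}\\0&\text{otherwise.}\end{cases}
$$
By the usual description of the cusps of $\Gamma_0(Mp^j)$, these functions form a basis of $\cB(M)$. We call the span of the $H_{t,\omega}$, for $\omega$ induced by a fixed primitive character, the \emph{$\omega$-part}. The space $\cB(1)$ is spanned by a single such function, which we denote by $H_0$.

\begin{lemma}\label{boundary}
\begin{itemize}
\item[a)] The generalized eigenspace of $U$ for the eigenvalue $p$ on classical symbols of level $M$ is contained in $\cB(M)$.
\item[b)] On the $\omega$-part of $\cB(M)$, $U$ acts by $p\,\omega(p)$ and $T_\ell$ by $\zeta+\ell\zeta^{-1}$, where $\zeta=\chi(\ell)\omega(\ell)^{-1}$.
\item[c)] Fix $M$ and $\ell\nmid Mp$. For almost all $\chi$ the operator $\ell+1+T_\ell$ is invertible on $\cB(M)$, and every $h'\in\cB(M\ell)$ with $t_1h'=t_2h'=h$ satisfies
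$$
h'=(1+V_\ell)(\ell+1+T_\ell)^{-1}h .
$$
\end{itemize}
\end{lemma}

\begin{proof}
a) By the Eichler--Shimura isomorphism, the classical symbols are the direct sum of the cuspidal and the boundary symbols. On the former the eigenvalues of $U$ have absolute value $\sqrt p$.

If $0<v_p(n)<j$, the stabilizer of $m/n$ in $\Gamma_M$ contains an element with $\chi(d)^2\ne1$, so every $H$ vanishes at $m/n$. The boundary symbols are therefore the direct sum of $\cB(M)$ and the space of $H$ supported on $\Z_{(p)}$. Both are stable under $(UH)(r)=\sum_aH((r-a)/p)$. On the second space this sum has at most one non-zero term, so the eigenvalues there have absolute value at most $1$.

b) If $p^j\mid n$, each cusp $(m-an)/pn$ contributes $\omega(p)H_{t,\omega}(m/n)$ to $UH_{t,\omega}$. For $T_\ell$ we may assume $\ell\mid n$. Then $\diag(\ell,1)$ contributes the factor $\zeta$, and each of the $\ell$ matrices $\mat1b0\ell$ contributes $\zeta^{-1}$.

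c) The eigenvalues of $\ell+1\pm T_\ell$ are $(1\pm\zeta)(1\pm\ell\zeta^{-1})$, which are non-zero for almost all $\chi$. By \eqref{traces} the map $(t_1,t_2):\cB(M\ell)\to\cB(M)^2$ is then surjective. It is bijective because $\dim\cB(M\ell)=2\dim\cB(M)$. The two sides of the formula have the same image under it.
\end{proof}

\section{Review of the two-variable $p$-adic $L$-function}

\subsection{Bianchi modular symbols}\label{bianchi}

The facts recalled here can be found in \cite{Ha}, \cite{Hi2} and \cite{CW}. The base change of $f$ to $K$ is cuspidal with trivial central character. Let $\pi$ be its finite part. Let $\psi$ be the character of $\A_\Q/\Q$ with $\psi_\infty(x)=e^{2\pi ix}$ and put $\psi_K(x):=\psi(\Tr(x/\delta))$. This character is trivial on $\A_\Q$ and has conductor $\cO_v$ at each finite place $v$. We realize $\pi$ in its $\psi_K$-Whittaker model and write $W[y]:=W(\diag(y,1))$. The normalized newvector satisfies
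$$
W^{\mathrm{new}}[y]=a(y\cO)/\Nm(y\cO),\qquad\text{where }L(f/K,s)=\sum_\fa a(\fa)\Nm\fa^{-s}.
$$

Put $k(t):=ct\,K_1(ct)$, where $c=4\pi/|\delta|$ and $K_1$ is the Bessel function, so that $k(0)=1$. On hyperbolic space $\C\times\R_{>0}$ consider
\begin{equation}\label{fourier}
P_W(z,t):=\sum_{\xi\in K^*}W[\xi]\,k(|\xi|t)\,e^{2\pi i\Tr(\xi z/\delta)} .
\end{equation}
Then $dP_W$ is the harmonic $1$-form attached to $W$. It decreases exponentially at all cusps, and $\gamma^*dP_{\pi(\gamma)W}=dP_W$ for $\gamma\in\GL_2(K)$. There is a period $\Omega\in\C^*$ such that for every $W$ in the $\bar\Q$-span of the translates of $W^{\mathrm{new}}$, the numbers
$$
\Phi_W\{r,s\}:=\Omega^{-1}\int_r^sdP_W,\qquad r,s\in\mathbb P^1(K),
$$
lie in a finitely generated subgroup of $\bar\Q$.

\subsection{The measures}

Let $I\subset\GL_2(\cO_p)$ consist of the matrices which are upper triangular modulo $p$. Let $W_p$ be the $I$-invariant vector at $p$ with $W_p[y]=(\alpha/p)^{v_p(\Nm y)}$ for $y\in\cO_p$ and $W_p[y]=0$ otherwise. With $g_{n,z}:=\mat{p^n}z01\in\GL_2(K\otimes\Q_p)$ one has
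$$
\sum_{z\in\cO_p/p}\pi(g_{1,z})W_p=\alpha^2W_p.
$$
Let $W=W_p\otimes W^p$, with $W^p$ in the $\bar\Q$-span of the translates of the newvector away from $p$. Then
$$
\mu_W\{r,s\}(z+p^n\cO_p):=\alpha^{-2n}\Phi_{\pi(g_{n,z})W}\{r,s\}
$$
defines a bounded $E$-valued measure on $\cO_p$.

For $\gamma\in\GL_2(K)\cap I$ write $\gamma W:=W_p\otimes\pi(\gamma)W^p$. Since $\gamma g_{n,z}\in g_{n,\gamma z}I$, we have
\begin{equation}\label{equivariance}
\mu_{\gamma W}\{\gamma r,\gamma s\}(\gamma X)=\mu_W\{r,s\}(X).
\end{equation}
For an ideal $\fa$ prime to $p$, generated by an idele $a$, let $W_\fa$ be the vector whose component away from $p$ is the translate of the newvector by $\diag(a^{-1},1)$. Let $\mu_\fa$ be the restriction of $\mu_{W_\fa}\{\infty,0\}$ to $\cO_p^*$. By \eqref{equivariance}, $\mu_{\beta\fa}(X)=\mu_\fa(\beta X)$ for $\beta\in K^*$ prime to $p$. In particular $\mu_\fa$ is invariant under $\cO^*$.

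Let $\cG:=\Gal(K(p^\infty)/K)$ be the ray class group, $\sigma_\fa\in\cG$ the Artin symbol, and $z\mapsto[z]$ the continuous homomorphism $\cO_p^*\to\cG$ with $[\beta]=\sigma_{\beta\cO}$.

\begin{definition}
The \emph{two-variable $p$-adic $L$-function} $\cL$ is the measure on $\cG$ whose restriction to $\sigma_\fa[\cO_p^*]$, for every $\fa$, is the image of $\mu_\fa$ under $z\mapsto\sigma_\fa[z]$.
\end{definition}

The number $\Omega\,\Phi_W\{\infty,0\}$ is the value at $s=0$ of the continuation of $\sum_\xi W[\xi]|\xi|^{-s}$. For a character $\vartheta$ of $\cG$ of conductor $p^n\cO$, $n\ge1$, this gives
\begin{equation}\label{interpolation}
\int_\cG\vartheta\,d\cL=\frac{\#\cO^*}{\Omega\,\alpha^{2n}}\Big(\sum_{z\in(\cO_p/p^n)^*}\vartheta([z])\psi_{K,p}(z/p^n)\Big)L(f/K,\vartheta^{-1},1).
\end{equation}
These values determine $\cL$. The $p$-adic $L$-functions of \cite{Hi1}, \cite{PR}, \cite{Ho} and \cite{Di} have the same interpolation property, up to a non-zero constant, translation by an element of $\cG$ and the normalization of the reciprocity map. None of these affects the statements below.

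\section{Statement of the main theorem}

\subsection{The cyclotomic derivative}

The group $G:=\cG/[\Z_p^*]$ is the Galois group over $K$ of the union of the ring class fields of $p$-power conductor. We have $G\simeq G_0\times\Z_p$, where $G_0$ is the torsion subgroup. A \emph{branch} is the set of continuous characters of $G$ with a given restriction to $G_0$.

The \emph{genus subgroup} $G_1\subset G_0$ consists of the $\sigma_\fd$, where $\fd$ runs through the squarefree products of ramified primes of $K$ (compare \cite{Co}, \cite{Va}). These elements are distinct, since an ideal with trivial image in $G$ is generated by a rational number.

By the Heegner hypothesis, $L(f/K,\eta,s)$ has sign $-1$ for every character $\eta$ of $G$ of finite order. Hence \eqref{interpolation} shows that
\begin{equation}\label{vanishing}
\int_\cG g\,d\cL=0\qquad\text{for all continuous functions $g$ on $G$.}
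\end{equation}
Let $\Nm:\cG\to\Z_p^*$ be the character with $\Nm\sigma_\fa=\Nm\fa$. The \emph{cyclotomic derivative} is the measure $\cL'$ on $G$ given by
$$
\cL'(g):=\int_\cG g\cdot\log\Nm\;d\cL .
$$

\begin{theorem}[Main theorem]\label{main}
Every character $\kappa$ of $G_1$ extends to a character $\eta_0$ of $G_0$ such that $\cL'(\eta)\neq0$ for almost all $\eta$ in the branch of $\eta_0$. In particular $\cL'\ne0$.
\end{theorem}

The proof is completed in section \ref{proof}. No assumption is made on the class number of $K$, on the splitting of $p$, or on the residual representation of $f$.

\begin{corollary}\label{allbranches}
Suppose that $(D,p)$ is one of $(-4,3)$, $(-4,5)$, $(-3,5)$, $(-3,7)$, or that $p=3$ splits in $K$ and the class group of $K$ is killed by $2$. Then $\cL'(\eta)\neq0$ for almost all characters $\eta$ of $G$.
\end{corollary}

\begin{proof}
Let $r$ be the number of primes dividing $D$. In these cases the class number is $2^{r-1}$ and $\cO_p^*/\Z_p^*\cO^*\simeq\Z/2\times\Z_p$. So $G_0$ has order $2^r$ and equals $G_1$.
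\end{proof}

\subsection{Relation to $p$-adic heights}

Let $A_f$ be the abelian variety attached to $f$. For a character $\eta$ of $G$ of finite order, cutting out the field $K_\eta$, let $A(\eta)$ be the subspace of $A_f(K_\eta)\otimes\bar\Q_p$ on which the Hecke operators act as on $f$ and $G$ acts by $\eta$. We use two known results.
\begin{itemize}
\item If $\cL'(\eta)\ne0$, there are Heegner points in $A(\eta)$ and $A(\eta^{-1})$ whose cyclotomic $p$-adic height pairing is non-zero. This follows from the $p$-adic Gross--Zagier formula, \cite{Di} Theorem B. For $p$ split and $D\neq-3$ odd it is \cite{Ho} Theorem A.
\item If $A(\eta)$ contains a non-zero Heegner point, it has dimension one (\cite{Ne} Theorem 3.2).
\end{itemize}
Theorem \ref{main} now gives:

\begin{corollary}\label{heights}
For almost all $\eta$ of finite order in the branches of theorem \ref{main}:
\begin{itemize}
\item[1)] The cyclotomic $p$-adic height pairing $A(\eta)\times A(\eta^{-1})\to\bar\Q_p$ is non-degenerate.
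\item[2)] One has $\mathrm{ord}_{s=0}\int_\cG\eta\exp(s\log\Nm)\,d\cL=\dim A(\eta)=1$.
\end{itemize}
In the cases of corollary \ref{allbranches} this holds for almost all ring class characters of $p$-power conductor.
\end{corollary}

\section{Overconvergent symbols with eigenvalue $p$}

\subsection{The critical Eisenstein symbol}

The next result is an analogue, for nebentypus of $p$-power conductor, of the formula proved in \cite{BD} and \cite{St}.

\begin{proposition}\label{eisenstein}
There is a symbol $\nu_\Eis\in\Symb(1)$ with
$$
U\nu_\Eis=p\,\nu_\Eis,\qquad\lambda_0(\nu_\Eis)=0,\qquad\lambda_1(\nu_\Eis)=L_p(1,\chi)^2\neq0,
$$
where $L_p(s,\chi)$ is the Kubota--Leopoldt $L$-function.
\end{proposition}

\begin{proof}
\emph{Step 1: Shintani distributions.}
Let $\mathcal V(g):=\lim_np^{-n}\sum_{a=0}^{p^n-1}g(a)$ be the Volkenborn distribution on $\Z_p$. Its moment generating function is $t/(e^t-1)$. For linearly independent $v,w\in\Z^2$ and a locally analytic function $B$ on $\Z_p^2$ put
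$$
I_{v,w}(B):={\sum_u}'\,(\mathcal V\otimes\mathcal V)\big((a,b)\mapsto B(u+av+bw)\big).
$$
Here $u$ runs through the lattice points of the closed parallelogram spanned by $v$ and $w$, with weight $1/2$ on the edges and $1/4$ at the vertices. On locally constant functions $I_{v,w}$ is $|\det(v,w)|$ times the Haar integral.

The moment generating function of $I_{v,w}$ is $\langle\xi,v\rangle\langle\xi,w\rangle\mathcal S(v,w)$. Here $\mathcal S(v,w)$ is the rational function which sums $e^{\langle\xi,u\rangle}$ over the lattice points of the cone spanned by $v,w$, with weight $1/2$ on the two rays and $1/4$ at the origin. It depends only on the cone, and
$$
\mathcal S(-v,w)=-\mathcal S(v,w),\qquad \mathcal S(v,v+w)+\mathcal S(v+w,w)=\mathcal S(v,w)+\tfrac14 .
$$
A distribution is determined by its moments. Hence $I_{kv,w}=|k|I_{v,w}$ for integers $k\ne0$. If $\partial_v$ is the derivative along $v$, then also
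\begin{equation}\label{threeterm}
I_{v,v+w}(\partial_wC)+I_{v+w,w}(\partial_vC)=I_{v,w}(\partial_{v+w}C)
\end{equation}
for all locally analytic $C$ which vanish near $0$.

\emph{Step 2: Definition of the symbol.}
Let $X:=\Z_p\times\Z_p^*$, with points $u=(m,n)$ regarded as column vectors. Functions on $X$ are extended by zero to $\Z_p^2$. Put $c:=1+p$, so that $\chi(c)^2\ne1$. Call a locally analytic function $B$ on $X$ \emph{normalized} if $B(cu)-\chi(c)^2B(u)$ is locally constant with Haar integral zero.

Let $A,A'$ be locally analytic functions on $X$ which are multiplied by $\chi(c)^2c^{-1}$ under $u\mapsto cu$ and satisfy $\partial_vA=\partial_wA'$. Integrating on small polydiscs, we find $B$ with
\begin{equation}\label{primitive}
\partial_wB=A,\qquad\partial_vB=A' .
\end{equation}
The function $B(cu)-\chi(c)^2B(u)$ has derivative zero, so $B$ becomes normalized after adding a constant. It is then unique up to a locally constant function with Haar integral zero. Therefore
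$$
J(v,w;A,A'):=\mathrm{sgn}\det(v,w)\cdot I_{v,w}(B)
$$
is well defined and linear in $(A,A')$. It changes sign when $(v,A)$ and $(w,A')$ are interchanged. It does not change when $(v,A)$ is replaced by $(kv,A/k)$.

Let $F$ be locally analytic on $\Z_p$. For $v=(v_1,v_2)\neq0$ with cusp $r=v_1/v_2$, put $F_r:=F(r)$ if $r\in\Z_p$ and $F_r:=0$ otherwise. Define
$$
A_v(u):=\chi(n)^2\,\frac{F(m/n)-F_r}{\det(v,u)} .
$$
This function is locally analytic on $X$, and $\partial_vA_v=\chi(n)^2n^{-2}F'(m/n)$ does not depend on $v$. For distinct cusps $r,s$, represented by $v,w$, we can thus put
$$
\nu_\Eis\{r,s\}(F):=J(v,w;A_v,A_w),
$$
and we put $\nu_\Eis\{r,r\}:=0$. This is continuous in $F$ and antisymmetric in $r,s$. For $\gamma\in\Gamma_0(p^j)$, the function $A_{\gamma v}(\gamma u)$ formed with $F$ is the function $A_v(u)$ formed with $F|\gamma$. So $\nu_\Eis|\gamma=\nu_\Eis$.

Three distinct cusps can be represented by $v$, $v+w$ and $w$. Let $B_1$ and $B_2$ be normalized solutions of \eqref{primitive} for the pairs $(v,v+w)$ and $(v+w,w)$. Then $\partial_vB_1=A_{v+w}=\partial_wB_2$, so there is a function $C$ on $X$ with $\partial_wC=B_1$ and $\partial_vC=B_2$. Moreover
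$$
\partial_v(B_1+B_2)=A_{v+w}+(\partial_{v+w}-\partial_w)B_2=A_w,
$$
and in the same way $\partial_w(B_1+B_2)=A_v$. Thus $\partial_{v+w}C=B_1+B_2$ is a normalized solution for $(v,w)$. By \eqref{threeterm}, $\nu_\Eis$ is a symbol.

\emph{Step 3: The action of $U$.}
Let $A_v^\flat$ be defined like $A_v$, except that $F_r$ is subtracted only where $m/n\equiv r \pmod p$. The set $X$ is the disjoint union of the $g_aX$, where $g_a=\mat pa01$ and $0\le a<p$. Choose the representatives $v,w$ in $p\Z^2$.

The function $A_{g_a^{-1}v}(u)$ formed with $F(a+px)$ equals $pA_v^\flat(g_au)$. Let $B_a$ be the normalized solution which computes the $a$-th term of $U\nu_\Eis$. Then $p^{-1}\sum_aB_a\circ g_a^{-1}$ is a normalized solution for $(A_v^\flat,A_w^\flat)$, and $I_{v,w}(B_a\circ g_a^{-1})=I_{g_a^{-1}v,g_a^{-1}w}(B_a)$. Hence
$$
(U\nu_\Eis)\{r,s\}(F)=p\,J(v,w;A_v^\flat,A_w^\flat).
$$
By symmetry it remains to show that $J(v,w;A_v^\flat-A_v,0)=0$. We may assume that $r\in\Z_p$ and that $v$ is primitive, so that $v_2$ is a unit. The difference $A_v^\flat-A_v$ is a constant multiple of $\phi(u)/\det(v,u)$, where $\phi(u)=\chi(n)^2$ if $n$ and $\det(v,u)$ are units and $\phi(u)=0$ otherwise. A normalized solution is
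$$
B(u)=\phi(u)\log\det(v,u)/\det(v,w).
$$
On each line $u+\Z_pv$ this function is locally constant with mean zero, because $\det(v,u)$ is constant and $n$ runs through $\Z_p$. So $I_{v,w}(B)=0$.

\emph{Step 4: The values of $\lambda_i$.}
For $v=(1,0)$, $w=(0,1)$ and $F=F_i$, a normalized solution is
$$
B(m,n)=-\chi(m)\chi(n)\frac{(\log m-\log n)^{i+1}}{i+1},
$$
supported on $(\Z_p^*)^2$. On such functions $I_{v,w}=\mathcal V\otimes\mathcal V$, because $\mathcal V(g(x+1))=\mathcal V(g)+g'(0)$. The standard formula $\mathcal V(\chi(x)\langle x\rangle^{1-s})=(s-1)L_p(s,\chi)$ gives $\mathcal V(F_0)=0$ and $\mathcal V(F_1)=-L_p(1,\chi)$. This yields the stated values. Finally, $L_p(1,\chi)\ne0$ by Brumer's theorem (\cite{Wa} Corollary 5.30).
\end{proof}

\subsection{The kernel of the specialization}

The eigenvalue $p$ has critical slope, so $\rho$ need not be injective on $S(M)$. The following statement replaces injectivity.

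\begin{proposition}\label{kernel}
Fix $M$. For almost all $\chi$, every $\nu\in S(M)$ with $\rho(\nu)=0$ satisfies $\lambda(\nu)=0$.
\end{proposition}

\begin{proof}
For each $n$ we can write $\nu=U^n\nu_n$ with $\rho(\nu_n)=0$. So the values of $\nu$ vanish on locally constant functions, and there is a distribution valued symbol $\nu'$ with
$$
\nu\{r,s\}(F)=\nu'\{r,s\}(F').
$$
It is $\Gamma_M$-invariant of weight $k(z)=\chi(z)^2z^{-2}$, that is, for the action $F\mapsto k(cx+d)F(\gamma x)$. It is killed by a power of $U-1$.

The sequence $U^{-n}\nu'$ is therefore bounded. By the formula for $U^n$, the values of $\nu'$ on the functions $1_{a+p^n\Z_p}(x)((x-a)/p^n)^i$ are bounded independently of $a,n,i$. Thus $\nu'$ is an ordinary symbol with values in measures. It is invariant under $\Gamma:=\Gamma_0(Mp)$, since $U$ lowers the level from $Mp^{i+1}$ to $Mp^i$ for $i\ge1$. It suffices to show that, for almost all $\chi$, the measure $\nu'\{\infty,0\}$ vanishes on $\Z_p^*$.

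Let $R:=\Z_p[[1+p\Z_p]]$, and let $\mathbb D$ be the module of $R$-valued measures on $\Z_p$ of weight $z\mapsto z^{-2}[\langle z\rangle]$. We use two facts of Hida theory (\cite{GS} \S5, \cite{PS}). The ordinary part $\mathbb M$ of the module of $\Gamma$-invariant $\mathbb D$-valued symbols is finitely generated over $R$. In an integer weight $k>0$, an ordinary measure valued symbol is determined by its classical specialization, that is, by its values on polynomials of degree at most $k$.

In every non-trivial weight $k$ of this family, the specializations of $\mathbb M$ span the ordinary measure valued symbols over $E$. Indeed, after inverting $p$ the symbols are $H^1_c(\Gamma,-)$ (\cite{AS} Proposition 4.2). The obstruction to lifting is an element of $H^2_c(\Gamma,\mathbb D\otimes E)=(\mathbb D\otimes E)_\Gamma$ on which $R$ acts through $k$. These coinvariants are generated by the Dirac measure at $0$ and are killed by $d^{-2}[\langle d\rangle]-1$ for all $d$ prime to $Mp$. So the obstruction vanishes.

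Choose a monic polynomial over $R$ which kills $U$ on $\mathbb M$, and write it as $(X-1)^bP(X)$ with $P(1)\neq0$. Let $\theta\in P(U)\mathbb M$, and consider its specialization $\theta_k$ in an integer weight $k>0$ with $k\equiv-2\pmod{p-1}$. It is killed by $(U-1)^b$. The eigenvalues of $U$ on $S_{k+2}(\Gamma)$ have complex absolute value greater than $1$. So the classical specialization of $\theta_k$ is a boundary symbol $\beta(s)-\beta(r)$, where $\beta(r)$ is a multiple of the evaluation of homogeneous polynomials at $r$.

The $\beta$ supported on $\Z_{(p)}$ form a $U$-stable subspace, and on the quotient $U$ is $p^k$ times an integral operator. Our $\beta$ is ordinary, hence supported on $\Z_{(p)}$. Such boundary symbols lift $U$-equivariantly to measure valued symbols, with $\beta(r)$ a multiple of the Dirac measure at $r$. This lift must be $\theta_k$, so $\theta_k\{\infty,0\}$ is supported at $0$. As this holds for infinitely many $k$, the measure $\theta\{\infty,0\}$ vanishes on $\Z_p^*$.

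For almost all $\chi$ the element $P(1)$ does not vanish at the weight $\chi(z)^2z^{-2}$. Then $P(U)$ is invertible on the generalized eigenspace for $U=1$. So $\nu'$ is a linear combination of specializations of elements of $P(U)\mathbb M$, and the claim follows.
\end{proof}

\section{Restriction to the modular curve}

\subsection{The restricted symbols}

For $n\ge j$ put
$$
Y_n:=\{z=x+p^ny\delta\mid x\in\Z_p,\ y\in\Z_p^*\}\subset\cO_p .
$$
The two images $z_1,z_2\in\C_p$ of a point $z\in Y_n$ are congruent to $x$ modulo $p^j$, so functions in $\mathbf A$ can be evaluated at them.

\begin{definition}
For $W=W_p\otimes W^p$ as above, $r,s\in\mathbb P^1(\Q)$ and $F\in\mathbf A$ put
$$
\nu_{W,n}\{r,s\}(F):=\alpha^{2n}\int_{Y_n}\chi(y)^{-1}\big(F(z_1)+F(z_2)\big)\,d\mu_W\{r,s\}(z).
$$
We write $\nu_W:=\nu_{W,j}$ and $\nu_\fa:=\nu_{W_\fa}$.
\end{definition}

\begin{lemma}\label{restriction}
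\begin{itemize}
\item[a)] One has $\nu_{\gamma W}=\nu_W|\gamma^{-1}$ for $\gamma\in\Sigma$. In particular, $\nu_\fa\in\Symb(N\cdot\Nm\fa)$ for integral $\fa$.
\item[b)] One has $U\nu_{W,n}=\nu_{W,n+1}$.
\item[c)] Let $\phi_n(z):=\chi(x/y)$ on $Y_n\cap\cO_p^*$ and $\phi_n(z):=0$ elsewhere. This function is invariant under $\Z_p^*$, and
$$
\lambda(U^{n-j}\nu_\fa)=\alpha^{2n}\int_{\cO_p^*}\phi_n(z)\,(2+\varepsilon\log\Nm z)\,d\mu_\fa(z).
$$
\end{itemize}
In b) we assume that $W=W_\fa$ with $\fa$ integral.
\end{lemma}

\begin{proof}
We have $\gamma z-\gamma\bar z=\det\gamma\,(z-\bar z)/\Nm(cz+d)$. So $\gamma$ preserves $Y_n$ and multiplies $y$ by $\det\gamma/d^2$ modulo $p^j$. Now a) follows from \eqref{equivariance}.

Away from $p$, the vector $W_\fa$ is fixed by the matrices $\mat pa01$ with $a\in\Z$. The definition of $\mu_W$ therefore gives
$$
\mu_W\{r,s\}(a+pX)=\alpha^{-2}\mu_W\Big\{\frac{r-a}p,\frac{s-a}p\Big\}(X).
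$$
The set $Y_{n+1}$ is the disjoint union of the $a+pY_n$ for $0\le a<p$, and $z\mapsto a+pz$ preserves the coordinate $y$. This proves b). Part c) follows from b) and $\chi(z_1)=\chi(z_2)=\chi(x)$.
\end{proof}

By lemma \ref{boundary} we obtain boundary symbols
$$
h_\fa:=\rho(e\nu_\fa)\in\cB(N\cdot\Nm\fa),\qquad h:=h_\cO\in\cB(N).
$$

\subsection{Adding a prime to the level}

\begin{lemma}\label{addprime}
Let $\fa$ be integral and let $\fl$ be a prime ideal of prime norm $\ell\nmid Np\,\Nm\fa$. For almost all $\chi$,
$$
h_{\fa\fl}=\tfrac12(1+V_\ell)\,Q_\ell\,h_\fa,\qquad\text{where }Q_\ell:=2a_\ell\,(\ell+1+T_\ell)^{-1}.
$$
\end{lemma}

\begin{proof}
By lemma \ref{restriction} a) we can compute the traces of $\nu_{\fa\fl}$ on $W_{\fa\fl}$. This vector is the translate of $W_\fa$ by $\diag(\varpi_\fl^{-1},1)$, where $\varpi_\fl$ is a uniformizer. As $\cO/\fl=\Z/\ell$, the representatives in the definition of $t_1$ are also representatives for $\GL_2(\cO_\fl)$ modulo its Iwahori subgroup. The trace is thus the Hecke operator at $\fl$ applied to $W_\fa$, which is $a(\fl)W_\fa=a_\ell W_\fa$.

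The vector $\diag(\ell,1)W_{\fa\fl}$ is the translate of $W_\fa$ by $\diag(\varpi_{\bar\fl},1)$, whether $\ell$ is split or ramified. So in the same way $t_2$ gives $a(\bar\fl)W_\fa=a_\ell W_\fa$. Hence $t_1h_{\fa\fl}=t_2h_{\fa\fl}=a_\ell h_\fa$, and lemma \ref{boundary} c) applies.
\end{proof}

\subsection{Relation to the Asai $L$-function}

\begin{proposition}\label{asai}
Let $h^{(1)}$ be the component of $h$ in the part of $\cB(N)$ with $\omega=1$. For almost all $\chi$,
$$
h^{(1)}=\sum_{m\mid N}c_mV_mH_0\qquad\text{with}\qquad\sum_{m\mid N}c_m\neq0 .
$$
\end{proposition}

\begin{proof}
\emph{Step 1: The values at the cusps.}
By definition, $\rho(\nu_\cO)$ is the restriction to $\mathbb P^1(\Q)$ of $\Phi_{W^\chi}$, where $W^\chi$ is the newvector away from $p$ and
$$
W_p^\chi=2\alpha^{-2j}\sum_{z\in Y_j\bmod p^{2j}}\chi(y)^{-1}\pi(g_{2j,z})W_p .
$$
For $m\in\Q_p^*$ we have $\psi_{K,p}(mz)=\psi_p(2mp^jy)$, so the sum over $y$ is a Gauss sum. It follows that $W_p^\chi[m]$ is a non-zero constant times $\chi(p^{2j}m)$ if $v_p(m)=-2j$, and is zero otherwise. As in lemma \ref{restriction} a), an element $\gamma\in\Gamma_N$ multiplies $W^\chi_p$ by $\chi(d)^{-2}$.

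Let $\beta$ be the restriction of $\Omega^{-1}dP_{W^\chi}$ to the upper half plane $\R\times\R_{>0}$. It is closed, decreases exponentially at the cusps and has nebentypus $\chi^2$. By the Eichler--Shimura isomorphism $\beta=\beta_c+dH$. Here $\beta_c$ is the sum of a holomorphic and an antiholomorphic cuspidal differential, and $H$ is a function of nebentypus $\chi^2$. The function $H$ extends continuously to $X_1(Np^j)$, and its values at the cusps are the boundary part of $\rho(\nu_\cO)$. Its mean over $X_1(Np^j)$ is zero, because $\chi^2\ne1$.

Let $\gamma=\mat10n1$ with $p^j\mid n$. The primitive of $\gamma^*\beta$ which vanishes at $\infty$ is $\Omega^{-1}P_{\pi(\gamma^{-1})W^\chi}$. It is also the sum of $H\circ\gamma-H(1/n)$ and a primitive of $\gamma^*\beta_c$ without constant Fourier coefficient. We average over the closed horocycle of height $t$. In \eqref{fourier} only the terms with $\xi\in\Q$ remain. The average of $H\circ\gamma$ tends to zero as $t\to0$, by the equidistribution of long closed horocycles \cite{Sa}. Thus
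\begin{align*}
-\Omega H(1/n)&=\lim_{t\to0}\sum_{m\in\Q^*}(\pi(\gamma^{-1})W^\chi)[m]\,k(|m|t)\\
&=\lim_{s\to0^+}\sum_{m\in\Q^*}(\pi(\gamma^{-1})W^\chi)[m]\,|m|^{-s}.
\end{align*}
The second equality follows by taking Mellin transforms. The last series converges absolutely for $s>0$ by the Ramanujan bound.

\emph{Step 2: The Euler product.}
Write $h^{(1)}=\sum_{t\mid N}g(t)H_{t,1}$. By lemma \ref{boundary} b) the projector $e$ is the identity on the part with $\omega=1$. So $g(t)$ is the average of $H(1/(tp^ju))$ over representatives $u$ of $(\Z/N)^*$.

For $q\mid N$ let $W_q$ be the newvector at $q$. For $0\le i\le v_q(N)$ let $W_{q,i}$ be the average of $\pi(\mat10{q^iu}1)W_q$ over $u\in\Z_q^*$. It is invariant under $\diag(\Z_q^*,1)$. Put
$$
Z_{q,i}(X):=\sum_{n\in\Z}W_{q,i}[q^n]X^n .
$$
This series does not depend on $\chi$, and it converges for $0<|X|<q$ because $\pi$ is tempered. Step 1 gives
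\begin{equation}\label{product}
g(t)=C_\chi\cdot\mathcal D_\chi(0)\prod_{q\mid N}Z_{q,v_q(t)}(\chi(q)),
\end{equation}
with $C_\chi\neq0$ independent of $t$, where
$$
\mathcal D_\chi(s)=\sum_{\substack{m\ge1\\(m,Np)=1}}\frac{a(m\cO)\chi(m)}{m^{2+s}}
=\frac{L^{(Np)}(\mathrm{Sym}^2f\otimes\chi,2+s)\,L^{(Np)}(\epsilon_K\chi,1+s)}{L^{(Np)}(\chi^2,2+2s)} .
$$
The last equality is the usual factorization of the Asai $L$-function of a base change, and the superscript means that the Euler factors at $Np$ are omitted. The symmetric square is cuspidal on $\GL_3$ by \cite{GJ}, and its $L$-function does not vanish at the edge of the critical strip by \cite{JS}. So $\mathcal D_\chi(0)$ is finite and non-zero.

\emph{Step 3: The local factors.}
We have $V_mH_0=\sum_{t\mid N}\chi\big((m,t)^2/m\big)H_{t,1}$, and these coefficients are products over $q\mid N$. Fix $q$, and put $a:=v_q(N)$ and $Y:=\chi(q)^{-1}$. For $v_q(m)=b$ the factor at $q$ is the function
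$$
g_b(i)=Y^{|i-b|-i},\qquad 0\le i\le a,
$$
of $i=v_q(t)$. The matrix $(Y^{|i-b|})$ has determinant $(1-Y^2)^a$. So the $g_b$ form a basis for almost all $\chi$. By summing a geometric series one checks that the linear form
$$
\Lambda_Y(g):=g(0)+(1-Y)\sum_{0<i<a}Y^ig(i)+Y^ag(a)
$$
takes the value $1+Y$ on every $g_b$. With \eqref{product} we find that the $c_m$ exist and
$$
\sum_{m\mid N}c_m=C_\chi\mathcal D_\chi(0)\prod_{q\mid N}\frac{\Xi_q(\chi(q))}{1+\chi(q)^{-1}},\qquad
\Xi_q(X):=\Lambda_{1/X}\big(i\mapsto Z_{q,i}(X)\big).
$$
The function $\Xi_q$ is holomorphic near the unit circle and does not depend on $\chi$. It suffices to show that it is not identically zero.

Here we use that $q=\fq\bar\fq$ splits. The components of $\pi$ at $\fq$ and $\bar\fq$ are the same unitary self-dual representation of $\GL_2(\Q_q)$, and the components of $\psi_K$ there are inverse to each other. So $W_q=W_\fq\otimes\overline{W_\fq}$. For $\gamma\in\GL_2(\Q_q)$ it follows that
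$$
\int_{\Q_q^*}(\pi(\gamma)W_q)[y]\,d^*y=\int_{\Q_q^*}|W_\fq(\diag(y,1)\gamma)|^2\,d^*y .
$$
The right side is the square of the invariant norm in the Kirillov model (\cite{JL} \S2). It is therefore a number $\|W_\fq\|^2>0$ independent of $\gamma$. Thus $Z_{q,i}(1)=\|W_\fq\|^2$ for all $i$, and $\Xi_q(1)=2\|W_\fq\|^2\neq0$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

A non-zero bounded measure on $\Z_p$ vanishes at only finitely many characters. So if theorem \ref{main} fails for $\kappa$, then $\cL'(\eta)=0$ for all $\eta$ which extend $\kappa$. We assume this and derive a contradiction.

\subsection{Choice of the auxiliary data}

For each non-trivial Dirichlet character $\omega$ modulo $N$ choose a prime $\ell_\omega\nmid Np$ which splits in $K$ and satisfies
$$
\omega(\ell_\omega)\ne1,\qquad a_{\ell_\omega}\ne0 .
$$
There are infinitely many such primes, because $(N,D)=1$ and the primes with $a_\ell=0$ have density zero \cite{Se2}. We take the $\ell_\omega$ distinct and fix a prime $\fl_\omega$ above each of them. In what follows $\fa$ is a divisor of $\prod_\omega\fl_\omega$, and $\fd$ is a squarefree product of ramified primes. For $\fb=\fa\fd$ put $Q_\fb:=\prod_{\ell\mid\Nm\fb}Q_\ell$.

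By lemma \ref{boundary} b), $Q_\ell$ acts on the $\omega$-part of $\cB(N)$ by the number
$$
q_\ell(\omega)=\frac{2a_\ell}{\ell+1+\zeta+\ell\zeta^{-1}},\qquad\zeta=\chi(\ell)\omega(\ell)^{-1}.
$$
The map $\zeta\mapsto\zeta+\ell\zeta^{-1}$ is injective on the unit circle. This has two consequences. First, $q_{\ell_\omega}(\omega)\ne q_{\ell_\omega}(1)$. Second, for almost all $\chi$ we have $q_\ell(1)\ne\pm1$ for all $\ell\mid D$.

Now fix $\chi$ with this last property, such that also proposition \ref{asai} holds, lemmas \ref{boundary} c) and \ref{addprime} hold for the finitely many levels and ideals involved, and proposition \ref{kernel} holds for $M=N|D|\prod_\omega\ell_\omega$. Then $\lambda$ factors through $\rho(S(M))$, and we regard it as a linear map on this space.

\subsection{Relations obtained from the vanishing of $\cL'$}

Let $\phi$ be a continuous function on $\cO_p^*/\Z_p^*$. We claim that
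\begin{equation}\label{relations}
\int\phi\,d\mu_{\fa\fd}=0,\qquad
\sum_\fd\kappa(\sigma_\fd)\int\phi(z)\log\Nm z\;d\mu_{\fa\fd}(z)=0 .
\end{equation}
As the measures are invariant under $\cO^*$, we may assume that $\phi$ is. The first equation is then \eqref{vanishing}. For the second, let $\tilde\phi$ be the function on $G$ with $\tilde\phi(\sigma_\fa[z])=\phi(z)$ which is zero on the other cosets. By assumption $\cL'$ vanishes on $\sum_\fd\kappa(\sigma_\fd)\tilde\phi(\sigma_\fd^{-1}\,\cdot\,)$. This gives the second equation with $\log\Nm(\fa\fd)+\log\Nm z$ in place of $\log\Nm z$, and the additional term vanishes by the first equation.

We apply \eqref{relations} to the functions $\phi_n$ of lemma \ref{restriction} c). Since $e\nu$ lies in the closed span of the $U^n\nu$, we get
$$
\lambda_0(h_{\fa\fd})=0,\qquad\sum_\fd\kappa(\sigma_\fd)\lambda(h_{\fa\fd})=0 .
$$
By lemma \ref{addprime} and \eqref{lambdaV}, for $\fb=\fa\fd$,
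$$
\lambda(h_\fb)=\big(1-\tfrac12\varepsilon\log\Nm\fb\big)\lambda(Q_\fb h).
$$
Here $Q_\fb h$ lies in $\rho(S(N))$, because this finite dimensional space is stable under the $T_\ell$. As $\lambda_0(h_\fb)=0$, it follows that $\lambda(h_\fb)=\lambda(Q_\fb h)$. Therefore, for every $\fa$,
\begin{equation}\label{final}
\lambda\Big(Q_\fa\prod_{\ell\mid D}\big(1+\kappa(\sigma_\fl)Q_\ell\big)\,h\Big)=0,
\end{equation}
where $\fl$ is the prime above $\ell$.

\subsection{End of the proof}

The operator $\prod_{\omega\ne1}(Q_{\ell_\omega}-q_{\ell_\omega}(\omega))$ is a linear combination of the $Q_\fa$. It kills each $\omega$-part of $\cB(N)$ with $\omega\neq1$, and it acts by a non-zero scalar on the part with $\omega=1$. The factors $1+\kappa(\sigma_\fl)Q_\ell$ also act by non-zero scalars on that part. Hence \eqref{final} implies
$$
\lambda(h^{(1)})=0 .
$$

On the other hand $\lambda(\nu_\Eis)\neq0$ by proposition \ref{eisenstein}. So $\rho(\nu_\Eis)$ is a non-zero element of $\cB(1)$, and thus a multiple of $H_0$. It follows that $H_0\in\rho(S(1))$, with $\lambda_0(H_0)=0$ and $\lambda_1(H_0)\ne0$. By \eqref{lambdaV} we have $\lambda(V_mH_0)=\lambda(H_0)$ for all $m\mid N$. Proposition \ref{asai} now gives
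$$
\lambda(h^{(1)})=\Big(\sum_{m\mid N}c_m\Big)\lambda(H_0)\neq0 .
$$
This contradiction proves theorem \ref{main}.\qed

\begin{remark}
The proof examines $\cL'$ in shrinking neighbourhoods of Artin symbols of ideals. To single out an arbitrary branch in the same way, one would have to control $\cL'$ near the elements of $G_0$ which are not Artin symbols. We do not know how to do this.
\end{remark}

\end{document}
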